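\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[2]{\medskip\emph{\underline{Step #1:} #2}\par\nopagebreak\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Fast and Slow Decay Rates of Neutral, Collisionless Plasmas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the decay rates of compactly supported solutions of the multispecies Vlasov-Poisson system in $\R^3$. For smooth data whose electric field is eventually bounded by a small multiple of $t^{-5/3}$, we find all possible rates: the field either vanishes identically or decays exactly like $t^{-m-2}$ for an integer $m\ge0$, and each derivative gains one more power. In particular, a nonzero field never decays exponentially. We then show that dispersive decay can fail for large data. For every finite $k$ and every sufficiently large ion-to-electron mass ratio, there is a neutral plasma with $C^k_c$ data whose charge density decays only like $t^{-2}$ and whose field decays more slowly than $t^{-5/3}$.
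\end{abstract}

\maketitle

\section{Introduction}

Consider $N$ species of particles with charges $q_\alpha$, masses $m_\alpha>0$, and charge-to-mass ratios $\sigma_\alpha=q_\alpha/m_\alpha$. In the absence of collisions and magnetic effects, their distribution functions $f^\alpha(t,x,v)\ge0$, with $x,v\in\R^3$, obey
\begin{equation}\tag{VP}\label{VP}
\left\{\begin{aligned}
&\partial_tf^\alpha+v\cdot\nabla_xf^\alpha+\sigma_\alpha E\cdot\nabla_vf^\alpha=0,\qquad f^\alpha(0)=f_0^\alpha,\\
&\rho=\sum_{\alpha=1}^Nq_\alpha\int f^\alpha\,dv,\qquad E=\nabla_x\Delta_x^{-1}\rho.
\end{aligned}\right.
\end{equation}
The total charge $\mcM=\int\rho\,dx$ is conserved, and the plasma is called neutral if $\mcM=0$. Data in $C^k_c(\R^6)$, $1\le k\le\infty$, launch a unique classical solution in both time directions. It retains its regularity and has compact support on bounded time intervals \cite{LP,Pf,S91}.

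Free transport suggests that $\rho$ and $E$ decay at least like $t^{-3}$ and $t^{-2}$. This is known for small data \cite{BD,IPWW} and for spherically symmetric plasmas with one sign of charge \cite{Ho,P21}. The expectation recorded in \cite{P22,MPB} is that it holds for all smooth solutions. Mattingly, Pankavich, and Ben-Artzi \cite{MPB} showed that cancellation of charge can produce the faster rates $t^{-m-3}$ and $t^{-m-2}$ for any $m\in\N$, and they have since treated small solutions of the Vlasov-Maxwell system \cite{MPB2}. The large data theory of \cite{P22,MPB} rests on an a priori decay hypothesis for the field.

Two questions remain: are these the only rates, and is the hypothesis needed? We show that under a weaker hypothesis they are the only rates for smooth data. We also show that the hypothesis cannot be removed in any class $C^k_c$ with $k$ finite. As far as we know, the solutions we construct are the first compactly supported classical solutions of \eqref{VP} that violate the dispersive rates.

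\medskip
\textbf{Organization of the paper.}
The results are stated in the rest of this section. Section \ref{sec:lem} contains the estimates needed for the classification, and Section \ref{sec:pf} proves both theorems. The construction of a self-similar profile, which is the longest argument, is deferred to Section \ref{sec:prof}.

\subsection{Overview}
We write $A(t)\lesssim B(t)$ if $A\le CB$ for large $t$, and $A\sim B$ if both $A\lesssim B$ and $B\lesssim A$. Initial data are always nonnegative and compactly supported. When they are merely continuous, a solution is required to be constant along the characteristics of its field, and the field must be continuous, bounded, and Lipschitz in $x$ on bounded time intervals.

\textbf{Field decay assumptions.} The hypothesis of \cite{P22,MPB} is
\begin{equation}\tag{A}\label{A}
\|E(t)\|_\infty\lesssim t^{-p}\quad\text{for some }p>\tfrac53.
\end{equation}
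We use the weaker condition
\begin{equation}\tag{A$_*$}\label{As}
\sigma^4\Big(\sum_\alpha|q_\alpha|\,\|f_0^\alpha\|_\infty\Big)\limsup_{t\to\infty}\big(t^{5/3}\|E(t)\|_\infty\big)^3<c_*,\qquad\sigma=\max_\alpha|\sigma_\alpha|,
\end{equation}
where $c_*>0$ is the absolute constant of Lemma \ref{L:crit}.

\subsection{Review of Previous Results}
The next two theorems are quoted for comparison and are not used in the proofs.

\begin{theorem}[\cite{S21,P22}]\label{old1}
Let $f_0^\alpha\in C_c^2$. If \eqref{A} holds, or if $\|\rho(t)\|_\infty\lesssim t^{-q}$ for some $q>2$, then $\|\rho(t)\|_\infty\lesssim t^{-3}$ and $\|E(t)\|_\infty\lesssim t^{-2}$, and the solution exhibits modified scattering.
\end{theorem}

\begin{theorem}[\cite{MPB}]\label{old2}
For each $m\in\N_0$ there is a neutral $C^{m+1}$ solution with $\|\rho(t)\|_\infty\sim t^{-m-3}$ and $\|E(t)\|_\infty\sim t^{-m-2}$. It satisfies $\|\nabla_x^kE(t)\|_\infty\lesssim t^{-m-3}$ for $1\le k\le m$.
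\end{theorem}

The solutions of Theorem \ref{old2} are found by making the first $m$ terms of an expansion of $\rho$ vanish. Such expansions are studied for small data in \cite{BVR,ST}.

\subsection{Notation}
For $t\ge1$ we use the inverted variables of \cite{FOPW},
\[
s=\frac1t,\qquad\xi=\frac xt,\qquad\eta=x-tv,\qquad g^\alpha(s,\xi,\eta)=f^\alpha(t,x,v),\qquad\varrho=t^3\rho,\qquad\mcE=t^2E.
\]
Then \eqref{VP} becomes
\begin{equation}\tag{VP$_g$}\label{VPg}
\partial_sg^\alpha+\eta\cdot\nabla_\xi g^\alpha+\frac{\sigma_\alpha}s\mcE\cdot\nabla_\eta g^\alpha=0,\qquad\varrho=\sum_\alpha q_\alpha\int g^\alpha d\eta,\qquad\mcE=\nabla\Delta^{-1}\varrho,
\end{equation}
and $\partial_s\varrho=-\nabla\cdot j$ with $j=\sum_\alpha q_\alpha\int\eta g^\alpha d\eta$. The operator $\mathbb P=\nabla\Delta^{-1}\mathrm{div}$ is bounded on every $H^k(\R^3)$. A quantity is $O(s^{-0})$ if it is $O(s^{-\theta})$ for every $\theta>0$.

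\subsection{Main Results}
Our first theorem lists every rate that is compatible with \eqref{As}.

\begin{theorem}\label{T1}
Let $f_0^\alpha\in C_c^\infty(\R^6)$ and assume \eqref{As}. Then exactly one of the following holds.
\begin{enumerate}[(a)]
\item $E(t,x)=0$ for all $t\ge0$ and $x\in\R^3$.
\item There are $m\in\N_0$ and a nonzero $\rho_m\in C_c^\infty(\R^3)$ such that, with $E_m=\nabla\Delta^{-1}\rho_m$ and for every $k\in\N_0$,
\[
\sup_{x\in\R^3}\Big|t^{m+2+k}\nabla_x^kE(t,x)-\nabla^kE_m\Big(\frac xt\Big)\Big|\to0\qquad(t\to\infty).
\]
Consequently $\|\nabla_x^kE(t)\|_\infty\sim t^{-m-2-k}$ and $\|\nabla_x^k\rho(t)\|_\infty\sim t^{-m-3-k}$.
\end{enumerate}
If $m\ge1$, the error in (b) is $O(t^{-1})$, and $f^\alpha(t,x+tv,v)$ converges at the rate $t^{-m}$ in every $C^k(\R^6)$. If charges of both signs are present, every $m\ge1$ is attained by a neutral plasma with $C_c^\infty$ data.
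\end{theorem}

\begin{remark}
Thus, for smooth compactly supported data, a nonzero field cannot decay faster than every power of $t$, and it cannot decay exactly like $t^{-p}$ for a non-integer $p>5/3$. The value $m=0$ is taken by every non-neutral solution satisfying \eqref{As}. The sharp rates for derivatives were left open in \cite{MPB}. The two-sided rate $t^{-m-3}$ stated there for $\nabla_x^kE$ is, for smooth solutions and $k\ge2$, only an upper bound.
\end{remark}

Our second theorem shows that \eqref{As} can fail.

\begin{theorem}\label{T2}
Let $\frac32<p<\frac53$. Consider two species with $q_+>0>q_-$, and suppose that the ratio $\frac{|q_-|/m_-}{q_+/m_+}$ is sufficiently large, depending on $p$. Then there is a spherically symmetric solution of \eqref{VP} with $\mcM=0$ such that
\[
f_0^\pm\in C_c^k(\R^6)\quad\text{for every integer }\ 0\le k<\frac{5-3p}{2p-3},
\]
and
\[
\|E(t)\|_\infty\sim t^{-p},\qquad\|\rho(t)\|_\infty\sim t^{-2}.
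\]
In particular, for each $k\in\N$ and each $p\in\big(\frac32,\frac{3k+5}{2k+3}\big)$, these rates are attained by a classical solution with $C_c^k$ data.
\end{theorem}

\begin{remark}
The conclusion of Theorem \ref{old1} is therefore false without a decay hypothesis, and its threshold $q>2$ is sharp in every class $C_c^k$ with $k$ finite. Lemma \ref{L:crit} applies to continuous data, and in that class the exponent $5/3$ in \eqref{A} and \eqref{As} cannot be lowered.
\end{remark}

\begin{remark}
Theorem \ref{T2} does not reach $C_c^\infty$ data. As $k\to\infty$ we need $p\to3/2$, and we have no bound on the required mass ratio that is uniform in this limit. We leave open whether \eqref{As} can fail for $C_c^\infty$ data, for comparable masses, or for a single species.
\end{remark}

\subsection{Strategy of the Proof}
For Theorem \ref{T1} we compare $\mcE$ with the field generated by free transport of the scattering state. One Duhamel estimate shows that the difference is smaller than $\mcE$ itself by a factor $s$, and it replaces the induction on orders in \cite{MPB}. Because of the compact support, the Fourier transform of the free density is analytic in $s$. The free density therefore has a finite order of vanishing unless it is zero.

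For Theorem \ref{T2} we construct a self-similar solution in which each species leaks out of a potential well made by the other. In self-similar variables, light electrons oscillate almost radially through the origin, so the charge they place within radius $r$ is proportional to $r$. This traps a small population of heavy ions near $r=1$. The ions that escape place a charge $\delta r^\gamma$ within radius $r$, where $\delta$ is small and $\gamma>1$. Far from the origin the ions dominate, and their field turns the electrons around at a radius $L\gg1$. Each species is nearly a family of test particles where it is confined, which allows a fixed point argument. Newton's shell theorem then lets us truncate the solution.

Radial focusing was used in \cite{BCP} to produce large fields in finite time. The picture also recalls self-similar infall in cosmology \cite{FG} and nested virtual electrodes in electrostatic confinement \cite{Hi}. No result from these works is used.

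\section{Preliminary Lemmas}\label{sec:lem}

\subsection{A Criterion for Dispersive Decay}
As in \cite{IPWW}, we estimate the field through the charge contained in balls.

\begin{lemma}\label{L:crit}
There is an absolute constant $c_*>0$ such that every solution with continuous data satisfying \eqref{As} has $\|E(t)\|_\infty\lesssim t^{-2}$.
\end{lemma}

\begin{proof}
Here $C$ is absolute and $C'$ may depend on the solution. Let $B=\sum|q_\alpha|\|f_0^\alpha\|_\infty$. Choose $\varepsilon>0$ with $B\sigma\varepsilon^3<c_*$ and $\sigma\|E(t)\|_\infty\le\varepsilon t^{-5/3}$ for large $t$. On the support of $f^\alpha(t)$,
\[
|x-tv|\le\mu(t):=C'+\sigma\int_0^tt'\|E(t')\|_\infty\,dt'.
\]
Fix $T\ge1$ such that the field bound and $\mu(t)\le4\varepsilon t^{1/3}$ hold for $t\ge T$.

Given $t\ge T$ and $x_0\in\R^3$, let $\mathcal N(r)=\sum|q_\alpha|\int_{|x-x_0|<r}\int f^\alpha(t)\,dv\,dx$. Then $|E(t,x_0)|\le C\int_0^\infty\mathcal N(r)r^{-3}dr$. For $r\le\varepsilon t^{1/3}$ we use $\mathcal N(r)\le CBr^3(\mu(t)/t)^3$, and for $r\ge\varepsilon tT^{-2/3}$ we use $\mathcal N(r)\le C'$.

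In the remaining range, write $r=\varepsilon t\tau^{-2/3}$ with $T\le\tau\le t$. A particle counted by $\mathcal N(r)$ has $|v-x_0/t|\le5r/t$ at time $t$, and its velocity changes by at most $\frac32r/t$ on $[\tau,t]$. At time $\tau$ it therefore lies in $\{|v-x_0/t|\le7r/t,\ |x-\tau v|\le\mu(\tau)\}$. Hence $\mathcal N(r)\le CB(r/t)^3\mu(\tau)^3$. Altogether,
\begin{equation}\label{crit}
t^2\|E(t)\|_\infty\le C'+CB\varepsilon\Big(t^{-2/3}\mu(t)^3+\int_T^t\tau^{-5/3}\mu(\tau)^3d\tau\Big).
\end{equation}

Let $W(t)=\sup_{T\le\tau\le t}\tau^{11/6}\sigma\|E(\tau)\|_\infty$. For $T\le\tau\le t$ we have $\mu(\tau)^3\le16\varepsilon^2\tau^{2/3}(C'+6W(t)\tau^{1/6})$. Thus \eqref{crit} gives $W(t)\le C'+Cc_*W(t)$, and $W$ is bounded if $c_*$ is small. Then $\mu(t)\lesssim t^{1/6}$, so the right side of \eqref{crit} is bounded.
\end{proof}

\subsection{Bounds in the Inverted Frame}

\begin{lemma}\label{L:reg}
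Let $f_0^\alpha\in C_c^\infty$ and $\|E(t)\|_\infty\lesssim t^{-2}$. Then $\varrho(s)$ is supported in a fixed ball and converges in every $C^k$ to some $\rho_0$ as $s\to0$. If $\rho_0\equiv0$, then the $g^\alpha(s)$ are supported in a fixed compact set and converge in every $C^k$ to limits $g_0^\alpha$, and $\|\mcE(s)\|_{H^k}=O(s)$ for every $k$.
\end{lemma}

\begin{proof}
Since $\mcE$ is bounded, $|\eta|\le C(1+|\ln s|)$ and $|\xi|\le C$ on the support of $g^\alpha(s)$. We claim that $\|g\|_{C^k}:=\max_\alpha\|g^\alpha(s)\|_{C^k}=O(s^{-0})$ for every $k$. This is clear for $k=0$. Assume it for $k-1$. For $\varphi$ supported in a fixed ball we have the classical estimate (see \cite{Gl})
\[
\|\nabla^2\Delta^{-1}\varphi\|_\infty\le C(1+\|\varphi\|_\infty)\ln(2+\|\nabla\varphi\|_\infty).
\]
Hence $\|\mcE\|_{C^{k-1}}=O(s^{-0})$ and $\|\nabla^k\mcE\|_\infty\le O(s^{-0})\ln(2+\|g\|_{C^k})$.

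Let $a_i=\max_\alpha\|\nabla_\xi^i\nabla_\eta^{k-i}g^\alpha\|_\infty$ for $0\le i\le k$. Differentiating \eqref{VPg} and integrating along characteristics gives
\[
a_i(s)\le C+\int_s^1\Big[Ca_{i+1}+O(\tau^{-0})\,\tau^{-1}(1+a_{i-1})\ln(2+\|g\|_{C^k})\Big]d\tau,
\]
where the first term in the integrand is absent for $i=k$ and the second for $i=0$. Fix $\theta\in(0,1)$ and set $Z=2+\sum_is^{i\theta}a_i$. Since $s\le\tau$ in the integral,
\[
Z(s)\le C+C\int_s^1\big(\tau^{-\theta}+\tau^{\theta/2-1}\big)Z\ln Z\,d\tau.
\]
The weight is integrable, so $Z$ is bounded and $a_i\le Cs^{-k\theta}$. As $\theta$ is arbitrary, the claim follows.

Now $\partial_s\varrho=-\nabla\cdot j=O(s^{-0})$ in every $C^k$, so $\varrho(s)=\rho_0+O(s^{1/2})$. If $\rho_0\equiv0$, then $\mcE=O(s^{1/2})$ in every $C^k$. The support of $g^\alpha$ is then bounded, and $\partial_sg^\alpha=O(s^{-3/4})$ in every $C^k$, so $g^\alpha$ converges. Finally $\partial_s\varrho=O(1)$, so $\varrho=O(s)$ in every $C^k$ and $\mcE=O(s)$ in every $H^k$.
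\end{proof}

\subsection{Comparison with Free Transport}
When $\rho_0\equiv0$, define
\[
h=\sum_\alpha q_\alpha g_0^\alpha,\qquad\varrho^{\rm fr}(s,\xi)=\int h(\xi-s\eta,\eta)\,d\eta,\qquad\mcE^{\rm fr}=\nabla\Delta^{-1}\varrho^{\rm fr}.
\]

\begin{lemma}\label{L:duh}
In the setting of Lemma \ref{L:reg} with $\rho_0\equiv0$, for every $k$ and $0<s\le1$,
\[
\|\mcE(s)-\mcE^{\rm fr}(s)\|_{H^k}\le C_k\,s\int_0^s\|\mcE(\tau)\|_{H^k}\frac{d\tau}\tau.
\]
\end{lemma}

\begin{proof}
By Duhamel's formula,
\[
g^\alpha(s,\xi,\eta)=g_0^\alpha(\xi-s\eta,\eta)-\int_0^s\frac{\sigma_\alpha}\tau\big[\nabla_\eta\cdot(\mcE g^\alpha)\big](\tau,\xi-(s-\tau)\eta,\eta)\,d\tau.
\]
Integrating by parts in $\eta$ gives $\varrho=\varrho^{\rm fr}-\nabla\cdot J$, where
\[
J(s,\xi)=\sum_\alpha q_\alpha\sigma_\alpha\int_0^s\frac{s-\tau}\tau\int(\mcE g^\alpha)(\tau,\xi-(s-\tau)\eta,\eta)\,d\eta\,d\tau.
\]
Thus $\mcE-\mcE^{\rm fr}=-\mathbb PJ$. The estimate follows because $g^\alpha$ is bounded in $C^k$ and has bounded support.
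\end{proof}

\begin{lemma}\label{L:wave}
Let $0\le g_0^\alpha\in C_c^\infty(\R^6)$ satisfy $\sum q_\alpha\int g_0^\alpha\,d\eta\equiv0$. Then there is a neutral solution of \eqref{VP} with $C_c^\infty$ data such that $\|E(t)\|_\infty\lesssim t^{-3}$ and $g^\alpha(s)\to g_0^\alpha$.
\end{lemma}

\begin{proof}
Given a field $d(s,\xi)$ on $[0,s_0]$, solve the transport equation in \eqref{VPg} with $d$ in place of $\mcE/s$ and with $g^\alpha(0)=g_0^\alpha$. Put $\mathcal Td(s)=-s^{-1}\int_0^s\mathbb Pj\,d\tau$. Since $\varrho(0)=0$, we have $s\mathcal Td=\nabla\Delta^{-1}\varrho$, so a fixed point of $\mathcal T$ solves \eqref{VPg}. Energy estimates, with Sobolev embedding in $\xi$ alone, give for each species
\begin{align*}
\tfrac d{ds}\|g\|_{H^3}&\le C(1+\|d\|_{H^3})\|g\|_{H^3},\\
\tfrac d{ds}\|g\|_{H^k}&\le C_k(1+\|d\|_{H^{k-1}})\|g\|_{H^k}+C_k\|d\|_{H^k}\|g\|_{H^3}\qquad(k\ge4),\\
\tfrac d{ds}\|g-\tilde g\|_{L^2}&\le C\|d-\tilde d\|_{L^2}\|g\|_{H^3}.
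\end{align*}
If $s_0\le1$ and $s_0\sup\|d\|_{H^3}\le1$, the supports lie in a fixed compact set, and $\|\mathcal Td(s)\|_{H^k}\le C_k\max_\alpha\sup_{\tau\le s}\|g^\alpha(\tau)\|_{H^k}$. For small $s_0$, the map $\mathcal T$ therefore preserves a ball of $L^\infty([0,s_0];H^3)$ and contracts it in the $L^\infty L^2$ norm.

The second estimate is linear in the top order norms. By induction on $k$, the iterates starting from $d=0$ are bounded in every $H^k$ on the same interval. The fixed point thus gives a smooth, compactly supported solution of \eqref{VP} for $t\ge1/s_0$, which extends back to $t=0$ by global existence.
\end{proof}

\section{Proofs of Theorems}\label{sec:pf}

\begin{proof}[Proof of Theorem \ref{T1}]
Lemmas \ref{L:crit} and \ref{L:reg} apply. If $\rho_0\not\equiv0$, they give (b) with $m=0$. Suppose $\rho_0\equiv0$. The Taylor coefficients of $\varrho^{\rm fr}$ at $s=0$ are
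\[
\rho_\ell(\xi)=\frac1{\ell!}\int(-\eta\cdot\nabla_\xi)^\ell h(\xi,\eta)\,d\eta.
\]
These are the limiting densities of \cite{MPB}.

Suppose first that some $\rho_\ell$ is nonzero, and let $m\ge1$ be the least such index. Then $\mcE^{\rm fr}=s^mE_m+O(s^{m+1})$ in every $H^k$. By Lemma \ref{L:duh}, $\mcE=O(s^i)$ with $i\ge1$ implies $\mcE-\mcE^{\rm fr}=O(s^{i+1})$. Starting from $i=1$, we obtain $\mcE=s^mE_m+O(s^{m+1})$ in every $H^k$, hence in every $C^k$. This is (b). The two-sided bounds hold because $E_m$ and $\rho_m$ are nonzero and vanish at infinity, so neither is a polynomial. Moreover, $f^\alpha(t,x+tv,v)=g^\alpha(s,v+sx,x)$, and the $s$-derivative of the right side is $O(s^{m-1})$ in every $C^k$. This gives the scattering rate.

Suppose instead that every $\rho_\ell$ vanishes. The Fourier transform of $\varrho^{\rm fr}(s)$ at frequency $\zeta$ is $\hat h(\zeta,s\zeta)$. It is entire in $s$ because $h$ has compact support, so $\varrho^{\rm fr}(s)\equiv0$ for all $s$. By Lemma \ref{L:duh}, the finite quantity $w(s)=\sup_{\tau\le s}\tau^{-1}\|\mcE(\tau)\|_{L^2}$ satisfies $w(s)\le Csw(s)$. Hence $\mcE=0$ for small $s$, and $f^\alpha(t,x,v)=g_0^\alpha(v,x-tv)$ for large $t$. The right side has zero charge density for all $t\ge0$, so it solves \eqref{VP} for all $t\ge0$. Uniqueness gives (a).

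Finally, let $m\ge1$, let $0\le\varphi\in C_c^\infty(\R^3)$ have integral one, and take $h=\varphi(\xi)\,\partial_1^m\varphi(\eta)$. Then $\rho_\ell\equiv0$ for $\ell<m$, and $\rho_m=\partial_1^m\varphi\not\equiv0$. If charges of both signs are present, we can write $h=\sum q_\alpha g_0^\alpha$ with $0\le g_0^\alpha\in C_c^\infty$. Lemma \ref{L:wave} provides the required solution.
\end{proof}

We turn to Theorem \ref{T2}. From now on, $\sigma_\pm=|q_\pm|/m_\pm>0$. Replacing $f^\pm$ by $|q_\pm|f^\pm$, we may assume that $\rho=\int(f^+-f^-)dv$. The system is unchanged if $f^\pm$ are multiplied and $\sigma_\pm$ are divided by the same constant, so only $\sigma_-/\sigma_+$ matters. Set
\[
a=2-p\in(\tfrac13,\tfrac12),\qquad\beta=3a-1,\qquad\nu=1-2a,\qquad b=a(1-a),\qquad\gamma=\frac{2-3a}{1-a}.
\]
Then $\beta,\nu>0$, $1<\gamma<\frac32$, and
\begin{equation}\label{ids}
\beta+3\nu=\gamma(1-a),\qquad(2-\gamma)(1-a)=a,\qquad\frac\beta\nu=\frac{5-3p}{2p-3}.
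\end{equation}
In the variables $\tau=\ln t$, $y=t^{-a}x$, $u=t^{1-a}v-ay$, motion with acceleration $t^{a-2}K(y)$ becomes
\begin{equation}\label{C}
y'=u,\qquad u'=\nu u+by+K(y).
\end{equation}
A bounded radial density $R$ has enclosed charge and field
\[
Q(r)=\int_0^r\bar r^2R(\bar r)\,d\bar r,\qquad E_R(y)=Q(|y|)\frac y{|y|^3}.
\]
The field $E_R$ is Lipschitz with constant $C\|R\|_\infty$, and it is $C^1$ if $R$ is continuous.

\begin{proposition}\label{P}
There is $\sigma_+>0$ such that, for all sufficiently large $\sigma_-$, there are continuous, rotation invariant functions $F_\pm(y,u)\ge0$ with the following properties. Here $R=\int(F_+-F_-)du$.
\begin{enumerate}[(a)]
\item $F_\pm\in C^k(\R^6)$ for every integer $k<\beta/\nu$, $R\not\equiv0$, and $\int F_\pm du\le C(1+|y|)^{\gamma-3}$.
\item $e^{-\beta\tau}F_\pm$ is constant along the solutions of \eqref{C} with $K=\pm\sigma_\pm E_R$.
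\item $|(1-a)y-u|\le C(1+|y|)^{\gamma-2}\ln(2+|y|)$ on $\supp F_\pm$.
\end{enumerate}
\end{proposition}

The proof is given in Section \ref{sec:prof}.

\begin{proof}[Proof of Theorem \ref{T2}]
We work on $t\ge1$ and shift time at the end. By (b), the functions $f^\pm=t^{-\beta}F_\pm(y,u)$ are transported by the field $E=t^{a-2}E_R(y)$, and their charge density is $\rho=t^{-2}R(|y|)$. This self-similar solution has infinitely many particles, so we truncate it.

\step{1}{The truncated data}
Let $\Lambda$ be large and $\Gamma(t)=\frac\Lambda2(t+\sqrt t)$. Multiply $f^\pm(1)$ by a smooth radial cutoff equal to one for $|x|\le\Lambda$ and to zero for $|x|\ge2\Lambda$. To one species, add a nonnegative, smooth, rotation invariant function supported in $\{\Lambda<|x|<2\Lambda,\ |x-v|<1\}$, chosen so that the total charge is zero. Call the result $\tilde f_1^\pm$. It is compactly supported and as regular as $F_\pm$.

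By (a) and \eqref{ids}, there is $M=C\Lambda^\gamma$, with $C$ independent of $\Lambda$, that bounds both $\iint(\tilde f_1^++\tilde f_1^-)$ and $\sup_t\int_{|x|\le\Gamma(t)}|\rho|\,dx$. Let $\mathcal C$ be the set of radial $\tilde\rho\in L^\infty([1,\infty)\times\R^3)$ satisfying
\[
\tilde\rho=\rho\ \text{ for }|x|\le\Gamma(t),\qquad|\tilde\rho|\le C_0t^{-3}(1+\ln t)^3\ \text{ for }|x|>\Gamma(t),\qquad\|\tilde\rho(t)\|_1\le M,
\]
with $C_0$ to be chosen. This set is nonempty, convex, and weak-$*$ compact. For $\tilde\rho\in\mathcal C$, let $\tilde E$ be its field and let $\tilde f^\pm$ be the transport of $\tilde f_1^\pm$ by $\tilde E$. By radial symmetry, $\tilde E=E$ for $|x|\le\Gamma(t)$. Also,
\begin{equation}\label{ext}
|E|+|\tilde E|\le C\Lambda^{\gamma-2}t^{-2}\qquad\text{for }|x|\ge\Lambda t/4,
\end{equation}
with $C$ independent of $\Lambda$ and $C_0$.

\step{2}{No particle enters the region $|x|<\Gamma(t)$}
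Let $r=|x|$ along a characteristic of $E$ or of $\tilde E$. The centrifugal term in $\ddot r$ is nonnegative. For large $\Lambda$, \eqref{ext} therefore gives
\[
(r-\Gamma)''\ge\tfrac18\Lambda t^{-3/2}-C\Lambda^{\gamma-2}t^{-2}>0\qquad\text{whenever }r\ge\Lambda t/4.
\]
A particle of $f^\pm$ or $\tilde f^\pm$ with $r\ge\Lambda$ at $t=1$ has $|x-v|\le1$ by (c), so $\dot r\ge\Lambda-1>\Gamma'(1)$. A particle that first reaches $r=\Gamma$ from inside has $\dot r\ge\Gamma'$ at that moment. In both cases convexity keeps it outside afterwards. Particles inside at time $t$ have thus always been inside, where the fields and the data agree. Hence $\tilde f^\pm=f^\pm$ for $|x|<\Gamma(t)$.

Since $x-tv=t^a((1-a)y-u)$, (c) and \eqref{ids} show that a particle reaching $r=\Gamma(t)$ has $|x-tv|\le1+\ln t$, provided $\Lambda$ is large. Outside, $|\frac d{dt}(x-tv)|\le1/t$ by \eqref{ext}. So $|x-tv|\le1+\ln t$ on the entire exterior part of $\supp\tilde f^\pm$. For a suitable $C_0$, depending only on $\|\tilde f_1^\pm\|_\infty$, the charge density of $\tilde f^\pm$ therefore belongs to $\mathcal C$.

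\step{3}{Conclusion}
We have defined a map of $\mathcal C$ into itself. If $\tilde\rho_i\rightharpoonup\tilde\rho$ weak-$*$, the fields are uniformly bounded and Lipschitz, and their time integrals along any fixed continuous curve converge. By Gronwall's inequality the characteristics converge, and so the new densities converge pointwise and boundedly. The map is thus weak-$*$ continuous, and the Schauder-Tychonoff theorem gives a fixed point.

The fixed point is a neutral solution of \eqref{VP}. Its density is continuous, so its field is $C^1$ in $x$, and it is the classical solution when the data are $C^1$. Since $\Gamma(t)/t^a\to\infty$ and the exterior contributions are of lower order, for large $t$ we have
\[
\|\tilde E(t)\|_\infty=t^{-p}\|E_R\|_\infty,\qquad\|\tilde\rho(t)\|_\infty=t^{-2}\|R\|_\infty.
\]
Replacing $t$ by $t+1$ completes the proof.
\end{proof}

\section{Self-Similar Profiles}\label{sec:prof}

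This section proves Proposition \ref{P}. Constants may depend on $a$ throughout.

\subsection{Beams}
By a central field we mean a bounded, Lipschitz field $K(y)=\kappa(|y|)y$. Let $\phi_\tau$ be the flow of \eqref{C}, and define
\[
V(r)=-\tfrac12br^2-\int_0^r\kappa(\bar r)\bar r\,d\bar r,\qquad H=\tfrac12|u|^2+V(|y|).
\]
Then
\begin{equation}\label{cons}
H'=\nu|u|^2,\qquad(y\times u)'=\nu\,y\times u,\qquad\det D\phi_\tau=e^{3\nu\tau}.
\end{equation}
With $\zeta=(1-a)y-u$ and $\omega=ay+u$, we also have
\begin{equation}\label{diag}
y=\zeta+\omega,\qquad\zeta'=-a\zeta-K,\qquad\omega'=(1-a)\omega+K.
\end{equation}

Suppose that $|K(y)|\le A|y|^{\gamma-2}$ for $|y|\ge1$. Choose $r_A\ge1$ with $Ar_A^{\gamma-3}\le b/2$, and set
\[
\mcO_A=\{|y|>r_A,\ y\cdot u>0\}.
\]
In $\mcO_A$ the radius satisfies $r''\ge br/2$, so this set is forward invariant. Let $S\ge0$ be a nonzero, rotation invariant function in $C_c^\infty(\R^6)$. We call $S$ a \emph{source with bounds $(A,B,T)$} if every $z\in\supp S$ satisfies
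\[
|\phi_\tau z|\le B\quad\text{for }-\infty<\tau\le T,\qquad\phi_Tz\in\mcO_A.
\]
The \emph{beam} of $S$ and its density are
\begin{equation}\label{beam}
F=\int_{-\infty}^\infty e^{-\beta\tau}S\circ\phi_\tau\,d\tau,\qquad n(|y|)=\int F\,du.
\end{equation}
Note that $F\circ\phi_\tau=e^{\beta\tau}F$.

\begin{lemma}\label{L:beam}
The following hold, with constants depending only on $A,B,T$ (and on $P$ in (a)).
\begin{enumerate}[(a)]
\item If $|y|\le P$ and $\phi_\tau(y,u)\in\supp S$, then $\tau\ge-C_P$ and $|u|\le C_P$. Hence $F$ and $n$ are continuous, and they are bounded by $C_P\|S\|_\infty$ for $|y|\le P$.
\item $|\zeta|\le C(1+|y|)^{\gamma-2}\ln(2+|y|)$ on $\supp F$.
\item There is a number $c$ with $C^{-1}\|S\|_1\le c\le C\|S\|_1$ such that $|r^{3-\gamma}n(r)-c|\le C\|S\|_1/r$ for $r\ge C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the orbit of $z\in\supp S$ for $\tau\ge T$. There $|y|\ge1+b(\tau-T)^2/4$ and $|K|\le A$. By \eqref{diag}, $\zeta$ is bounded and $\omega=e^{(1-a)\tau}v_z+O(1)$ for some vector $v_z$. Thus
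\begin{equation}\label{hub}
y=e^{(1-a)\tau}v_z+O(1),\qquad u=(1-a)y+O(1).
\end{equation}
Together with the lower bound on $|y|$, this gives (a) and $C^{-1}\le|v_z|\le C$. Then $K=O(e^{-a\tau})$ by \eqref{ids}, so $\zeta=O((1+|\tau|)e^{-a\tau})$, which is (b).

For large $r$, the orbit crosses $|y|=r$ exactly once, at a time $\tau_z(r)$. Changing variables by \eqref{cons} and using \eqref{ids},
\[
4\pi\int_0^r\bar r^2n(\bar r)\,d\bar r=\int S(z)\int_{-\infty}^{\tau_z(r)}e^{\gamma(1-a)\tau}d\tau\,dz.
\]
By \eqref{hub}, $e^{(1-a)\tau_z}|v_z|=r+O(1)$ and $1/\tau_z'(r)=(1-a)r+O(1)$. Differentiating in $r$ gives (c) with $c=\frac1{4\pi(1-a)}\int S|v_z|^{-\gamma}dz$.
\end{proof}

\subsection{The Electrons}
We describe the electrons in the variables $(Y,U)=(y,u)/L$, with $L$ large. In the limit they will feel the singular field $K_\infty(Y)=-|Y|^{\gamma-3}Y$, whose potential is
\[
V_\infty(P)=\frac{P^{\gamma-1}}{\gamma-1}-\frac b2P^2.
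\]
It increases up to its maximum at $P_b=b^{-1/(3-\gamma)}$ and decreases afterwards. For $w>0$, let $P_w(\tau)$, $\tau\ge0$, solve
\begin{equation}\label{scal}
P''=\nu P'+bP-|P|^{\gamma-2}\sgn P,\qquad P(0)=0,\quad P'(0)=w.
\end{equation}
The energy $\frac12P'^2+V_\infty(|P|)$ is nondecreasing, so every zero of $P$ is crossed with speed at least $w$. Near a zero we may take $P$ as the independent variable. The equation for $P'$ is then Lipschitz in $P'$ and integrable in $P$, because $\gamma>1$. So $P_w\in C^1$ exists globally, is unique, and depends continuously on $w$.

Choose $w_0$ with $\frac12w_0^2$ slightly less than $V_\infty(P_b)$. While crossing $[0,P_b/2]$, the solution gains energy $\nu\int P'\,dP$. This gain is bounded below independently of how close $\frac12w_0^2$ is to $V_\infty(P_b)$. We may therefore assume that the energy comes to exceed $V_\infty(P_b)$, so that $P_{w_0}'>0$ always and $P_{w_0}\to\infty$.

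Fix a small $\tau_0>0$, a number $P_1<P_b$, and a smooth bump $\psi(P,W)\ge0$ that is positive at $(P_{w_0}(\tau_0),P'_{w_0}(\tau_0))$. We choose them so that on $\supp\psi$
\begin{equation}\label{well}
0<P<P_1,\qquad\tfrac12W^2+V_\infty(P)<V_\infty(P_1),
\end{equation}
and so that the solutions of the equation in \eqref{scal} starting in $\supp\psi$ have $P'>0$ and tend to infinity. Let $\chi\ge0$ be a smooth function on $\R$ that is positive exactly on $(0,1)$. For $L\ge1$, set
\[
S_L(Y,U)=\psi\Big(|Y|,\frac{Y\cdot U}{|Y|}\Big)\chi\Big(L|Y\times U|-\frac1L\Big).
\]
Then $0<|Y\times U|\le2/L$ on $\supp S_L$, and $\|S_L\|_1\le CL^{-2}$.

The limiting electron density is
\[
n_0(|y|)=\int G_0(|U|,|y\times U|)\,dU,\qquad G_0(w,\lambda)=\int_0^\infty e^{-\beta\tau}\psi(|P_w|,P_w'\sgn P_w)\,\chi(e^{\nu\tau}\lambda)\,d\tau.
\]
The function $G_0$ is bounded, is continuous for $w>0$, and has bounded support. It vanishes at $\lambda=0$ and is positive for $w$ near $w_0$ and small $\lambda>0$. Moreover,
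\[
r^2n_0(r)=2\pi\int_\R\int_0^\infty G_0\big(\sqrt{W^2+\lambda^2/r^2},\lambda\big)\lambda\,d\lambda\,dW.
\]
Hence $n_0$ is continuous and
\begin{equation}\label{n0}
n_0(0)=0,\qquad n_0(r)>0\ \text{ for }r>0,\qquad\lim_{r\to\infty}r^2n_0(r)\in(0,\infty).
\end{equation}

\begin{lemma}\label{L:el}
There is a constant $C_-$, depending only on $a$, with $n_0\le C_-(1+r)^{-2}$ and the following property. Let $L_i\to\infty$. Let $K_i$ be central fields such that $|Y|^{2-\gamma}(K_i-K_\infty)$ is uniformly bounded and tends to zero uniformly on $|Y|\ge\theta$ for each $\theta>0$.

Then, for large $i$, $S_{L_i}$ is a source for $K_i$ with bounds depending only on $a$, and the backward orbits of its support lie in $|Y|<P_1$. If $G_i$ is its beam, the function $n_i(|y|)=\int G_i(y/L_i,U)\,dU$ satisfies
\begin{equation}\label{nbd}
n_i(r)\le C_-(1+r)^{-2}(1+r/L_i)^{\gamma-1},
\end{equation}
and $n_i\to n_0$ locally uniformly on $[0,\infty)$.
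\end{lemma}

\begin{proof}
For large $i$ we may take $A=2$. By dominated convergence, $V_i\to V_\infty$ locally uniformly on $[0,\infty)$. So \eqref{well} gives $H_i<V_i(P_1)$ on $\supp S_{L_i}$. By \eqref{cons}, the backward orbits stay in $|Y|<P_1$ with bounded $U$. The forward radial orbits of $K_\infty$ that start in $\supp\psi$ stay away from $Y=0$ and lie in $\mcO_2$ at a common time $T$. By Gronwall's inequality, the same holds for the $K_i$-orbits of $\supp S_{L_i}$. This proves the assertions about the source.

Fix a large $P$. For $|y|\le PL_i$, Lemma \ref{L:beam}(a) and \eqref{cons} show that $G_i(y/L_i,\cdot)$ is bounded and supported in $\{|U|\le C,\ |y\times U|\le C\}$. This set has measure at most $C(1+|y|)^{-2}$. For $r\ge PL_i$, Lemma \ref{L:beam}(c) gives $n_i(r)\le CL_i^{-2}(r/L_i)^{\gamma-3}$. These two bounds give \eqref{nbd}.

For the convergence, let $y_i\to y$ and $U\ne0$. Let $(Y_i,U_i)$ be the $K_i$-orbit starting at $(y_i/L_i,U)$. We claim that
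\begin{equation}\label{orb}
(Y_i,U_i)\to(P_{|U|},P'_{|U|})\,U/|U|
\end{equation}
locally uniformly for $\tau\ge0$. On a bounded time interval the orbits are uniformly bounded, by \eqref{cons} and $|V_i(r)|\le C(1+r^2)$. Since $H_i$ is nondecreasing and $|V_i(r)|\le Cr^{\gamma-1}$ for $r\le1$, there is $\theta>0$ such that $|U_i|\ge|U|/2$ whenever $|Y_i|\le\theta$ and $i$ is large.

Consider a time interval of length $\ell$ on which $|Y_i|\le\theta$. As long as $U_i$ stays within $|U|/4$ of its starting value, the coordinate of $Y_i$ along that starting value increases at a rate between two positive constants. Therefore
\[
\int|K_i(Y_i)|\,d\tau\le C\int_{-C\ell}^{C\ell}|x|^{\gamma-2}dx\le C\ell^{\gamma-1}.
\]
For small $\ell$, this bound keeps $U_i$ within that distance on the whole interval. The fields are uniformly bounded on $|Y|\ge\theta/2$, so the $U_i$ are equicontinuous.

Any subsequential limit is a $C^1$ curve with zero angular momentum. It solves the limiting equation where $Y\ne0$ and has nonzero velocity where $Y=0$. It therefore moves on the line through $U$ and solves \eqref{scal}. This proves \eqref{orb}.

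Forward orbits of $\supp S_{L_i}$ stay away from $Y=0$, so only $\tau\ge0$ contributes to $G_i(y_i/L_i,U)$ for large $i$. Also $L_i|Y_i\times U_i|=e^{\nu\tau}|y_i\times U|$. Dominated convergence in $\tau$ gives $G_i(y_i/L_i,U)\to G_0(|U|,|y\times U|)$. Dominated convergence in $U$ then gives $n_i(|y_i|)\to n_0(|y|)$. As the convergent sequence $y_i$ was arbitrary, the convergence is locally uniform.
\end{proof}

\subsection{The Ions}
Let $Q_0(r)=\int_0^r\bar r^2n_0\,d\bar r$ and $\bar n=Q_0/r^3$. By \eqref{n0}, $\bar n$ is positive and $C^1$ on $(0,\infty)$, and $\bar n(0+)=0$. Choose $r_0$ with $\bar n'(r_0)>0$, and set $\sigma_+=b/\bar n(r_0)$.

\begin{lemma}\label{L:ion}
There are a function $S_+$, a compact interval $I\subset(0,\infty)$, and positive constants $\delta_1,r_1,r_2,C_+$ with the following property. Suppose that
\begin{equation}\label{Rcond}
|R|\le(C_-+1)(1+r)^{\gamma-3}\ \text{ on }(0,\infty),\qquad|R+n_0|\le\delta_1\ \text{ on }(0,r_2).
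\end{equation}
Then $S_+$ is a source for $K=\sigma_+E_R$, with bounds independent of $R$. The orbits of its support lie in $|y|\ge r_1$. The backward orbits lie in $|y|\in I$, and $V''>0$ on $I$. With $c$ as in Lemma \ref{L:beam}(c), the normalized density $n_+=n/c$ satisfies
\begin{equation}\label{Kp}
n_+\ge0,\qquad n_+=0\ \text{ on }(0,r_1),\qquad|n_+-r^{\gamma-3}|\le C_+r^{\gamma-4}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $A=\sigma_+(C_-+1)$. Consider first $R=-n_0$. Then $V'=r(\sigma_+\bar n-b)$, so $V'(r_0)=0$ and $V''(r_0)>0$. Choose $I$ around $r_0$ with $V''>0$ on $I$. Choose $H_1$ strictly between $V(r_0)$ and the values of $V$ at the endpoints of $I$. The open set $\mathcal W=\{|y|\in\mathrm{int}\,I,\ H<H_1\}$ is backward invariant.

The set of points whose forward orbit stays in a given ball is mapped into itself by $\phi_1$, which multiplies measure by $e^{3\nu}$. It is therefore a null set. So there is $z_+\in\mathcal W$ with $y\times u\ne0$ and an unbounded forward orbit. Along this orbit $\zeta$ is bounded by \eqref{diag}, so $|y|$ is unbounded and the orbit enters $\mcO_A$ at some time $T$. It never meets $y=0$, by \eqref{cons}.

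Let $S_+$ be a smooth, rotation invariant bump supported in a small neighborhood of the rotations of $z_+$. Let $r_2$ exceed $\max I$ and all radii reached from this neighborhood up to time $T$. Under \eqref{Rcond}, the functions $K$, $V$, and $V''$ differ from their values for $R=-n_0$ by $O(\delta_1)$ on $(0,r_2)$. For small $\delta_1$, the assertions about orbits follow from the monotonicity of $H$ and from continuous dependence on $[0,T]$. Finally, \eqref{Kp} follows from Lemma \ref{L:beam}(a) and (c).
\end{proof}

\subsection{Closing the Construction}

\begin{proof}[Proof of Proposition \ref{P}]
We look for $R=\delta n_+-n_-$, and write $Q_\pm=\int_0^r\bar r^2n_\pm\,d\bar r$, so that $Q=\delta Q_+-Q_-$.

\step{1}{Choice of parameters}
Let $\mcK_+$ be the set of $n_+\in L^\infty(0,\infty)$ satisfying \eqref{Kp}. It is nonempty by Lemma \ref{L:ion}. Uniformly on $\mcK_+$, we have $n_+\le C(1+r)^{\gamma-3}$ and $Q_+=r^\gamma/\gamma+O(r^{\gamma-1})$. Fix $1<\gamma_1<\gamma_2<\gamma$, and fix $\vartheta\in(0,1)$ with $\vartheta P_1^{\gamma-3}>b$. We make the following choices in order, each uniformly on $\mcK_+$.
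\begin{enumerate}[(i)]
\item By \eqref{n0} and \eqref{Kp}, choose $r_3>\max(r_1,r_2)$ such that $rQ_+'\ge\gamma_2Q_+$ and $rQ_0'<\gamma_1Q_0$ for $r\ge r_3$.
\item Choose $\delta>0$ such that $\delta n_+\le\min\{\delta_1/2,(1+r)^{\gamma-3}\}$ everywhere and $\delta Q_+\le Q_0/2$ on $(0,r_3]$. This is possible because $Q_+=0$ on $(0,r_1)$ and $Q_0>0$.
\item Choose $r_4>r_3$ such that $\delta Q_+-C_-(1+P_1)^{\gamma-1}r\ge\vartheta\delta r^\gamma/\gamma$ for $r\ge r_4$.
\item Choose $\delta_2\in(0,\delta_1/2)$ such that $|n_--n_0|\le\delta_2$ on $(0,r_4)$ implies $Q_-\ge Q_0/2$ on $[r_1,r_4]$ and $rQ_-'\le\gamma_1Q_-$ on $[r_3,r_4]$.
\end{enumerate}
Finally, let $L$ be large and put $\sigma_-=\gamma L^{3-\gamma}/\delta$. Every large value of $\sigma_-$ is of this form. Let $\mcK_-$ be the set of $n_-$ satisfying
\[
0\le n_-\le C_-(1+r)^{-2}(1+r/L)^{\gamma-1},\qquad|n_--n_0|\le\delta_2\ \text{ on }(0,r_4).
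\]
It contains $n_0$. The set $\mcK=\mcK_+\times\mcK_-$ is convex and weak-$*$ compact.

\step{2}{The fixed point}
Let $(n_+,n_-)\in\mcK$. Then $R=\delta n_+-n_-$ satisfies \eqref{Rcond}. Let $F_+$ be $\delta/c$ times the beam of $S_+$ in the field $\sigma_+E_R$. By Lemma \ref{L:ion}, $\tilde n_+=\delta^{-1}\int F_+du$ belongs to $\mcK_+$.

In the variables $(Y,U)$, the electron field $-\sigma_-E_R$ becomes
\[
K_L(Y)=\frac{\gamma\,Q(L|Y|)}{\delta\,(L|Y|)^\gamma}\,K_\infty(Y).
\]
On $\mcK$ we have $|Q(r)|\le Cr^\gamma$ and
\[
\Big|\frac{\gamma Q(r)}{\delta r^\gamma}-1\Big|\le\frac Cr+\frac C\delta\Big(\frac1r+\frac1L\Big)^{\gamma-1},
\]
with $C$ independent of $L$. So any sequence of such fields with $L\to\infty$ satisfies the hypotheses of Lemma \ref{L:el}. It follows that, for all large $L$ and all elements of $\mcK$, $S_L$ is a source for $K_L$. Moreover, if $G$ is its beam and
\[
F_-(y,u)=L^{-3}G(y/L,u/L),
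\]
then $\tilde n_-=\int F_-du$ belongs to $\mcK_-$. Otherwise a sequence of exceptions would contradict the lemma.

Fix such an $L$. The map $(n_+,n_-)\mapsto(\tilde n_+,\tilde n_-)$ sends $\mcK$ into itself, and we check that it is weak-$*$ continuous. Weak-$*$ convergence of $R$ gives locally uniform convergence of the uniformly Lipschitz fields $E_R$, and hence of the flows. By Lemma \ref{L:beam}(a) and dominated convergence, the beams and their densities converge pointwise. The constants $c$ converge because the asymptotics in Lemma \ref{L:beam}(c) are uniform.

The Schauder-Tychonoff theorem now gives a fixed point. For it, $R=\int(F_+-F_-)du$ is continuous and $E_R\in C^1$. It is nonzero because $Q>0$ for large $r$. Statements (b) and (c) and the density bound in (a) follow from Lemma \ref{L:beam}. It remains to prove the regularity.

\step{3}{The backward orbits converge to spheres}
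The electron potential, in the variable $r=|y|$, satisfies $V'=r(\sigma_-Q/r^3-b)$. We locate its critical points in $(0,LP_1]$.

On $(0,r_3]$, (ii) and (iv) give $Q\le0$, so $V'<0$. On $[r_4,LP_1]$, (iii) gives $\sigma_-Q/r^3\ge\vartheta(r/L)^{\gamma-3}>b$, so $V'>0$. At a critical point in $[r_3,r_4]$ we have $Q=br^3/\sigma_->0$, so by (i) and (iv),
\[
rQ'-3Q\ge(\gamma_2-\gamma_1)Q_--\frac{3br^3}{\sigma_-}\ge\frac{\gamma_2-\gamma_1}2Q_0(r_3)-\frac{3br_4^3}{\sigma_-}>0
\]
for large $L$. Thus $V''>0$ at every critical point, and there is exactly one, which we call $r_-$.

By \eqref{cons}, the limit set of a bounded backward orbit is a connected set of equilibria. A backward electron orbit from the support of the source therefore converges either to the origin of $\R^6$ or to the sphere $\Sigma_-=\{|y|=r_-,\ u=0\}$. We exclude the first possibility. For $|y|\le r_3$ the electron field is $\kappa y$ with $\kappa\ge0$, so $\Theta=\frac12|y|^2$ satisfies
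\[
(e^{-\nu\tau}\Theta')'=e^{-\nu\tau}\big(|u|^2+(b+\kappa)|y|^2\big)\ge2\sqrt b\,e^{-\nu\tau}|y\times u|.
\]
The right side is a positive constant, by \eqref{cons} and the choice of $S_L$. If the orbit converged to the origin, we would get $\Theta'<0$ for all very negative $\tau$. This contradicts $0<\Theta\to0$ as $\tau\to-\infty$.

Likewise, the backward ion orbits converge to $\Sigma_+=\{|y|=r_+,\ u=0\}$, where $r_+$ is the unique critical point of the ion potential in $I$. Components of sublevel sets of $H$ form a basis of open, backward invariant neighborhoods of $\Sigma_\pm$. By compactness, the convergence is uniform on the supports of the sources. Consequently $F_\pm$, and hence $R$, vanish near $y=0$. The radial formula for $E_R$ then shows that $R\in C^i$ implies $E_R\in C^{i+1}$.

\step{4}{Regularity}
Let $1\le k<\beta/\nu$ and choose $\nu'>\nu$ with $k\nu'<\beta$. Fix one species. Denote its source, in the variables $(y,u)$, by $S$, its sphere by $\Sigma$, and the union of the backward orbits of $\supp S$ by $\mathcal B$.

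At a point of $\Sigma$, the Hessian of $V(|y|)$ has eigenvalues $0$, $0$, and $V''>0$. Each eigenvalue of the linearization of \eqref{C} solves $z^2-\nu z+\lambda=0$ with $\lambda\ge0$, so its real part is at most $\nu$. By rotation invariance, there is $T_1$ such that $\|D\phi_{T_1}\|<e^{\nu'T_1}$ on $\Sigma$, and hence on a neighborhood of $\Sigma$. By Step 3, an orbit segment ending in $\mathcal B$ lies in this neighborhood except during a final interval of bounded length. The chain rule gives
\[
\|D\phi_\tau(z)\|\le Ce^{\nu'\tau}\qquad\text{whenever }\tau\ge0\text{ and }\phi_\tau z\in\mathcal B.
\]

Suppose that $E_R\in C^i$ with $i\le k$. For $2\le l\le i$, the derivative $D^l\phi_\tau$ solves the linearized equation with zero data. Its forcing is a sum of products of lower derivatives of $\phi_\tau$ of total order $l$, with coefficients bounded on $\mathcal B$. By induction and Duhamel's formula, under the same condition on $z$ and $\tau$,
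\[
\|D^l\phi_\tau(z)\|\le C\int_0^\tau e^{\nu'(\tau-\tau')}e^{l\nu'\tau'}d\tau'\le Ce^{l\nu'\tau}.
\]
Thus the derivatives of $S\circ\phi_\tau$ of order at most $i$ are $O(e^{k\nu'\tau})$ for $\tau\ge0$. On compact sets, only a bounded range of negative $\tau$ contributes to \eqref{beam}, by Lemma \ref{L:beam}(a). Since $k\nu'<\beta$, the integral \eqref{beam} converges locally in $C^i$.

So $F_\pm\in C^i$, hence $R\in C^i$, and hence $E_R\in C^{i+1}$. Starting from $i=1$, we conclude that $F_\pm\in C^k$.
\end{proof}

\end{document}
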